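\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\M}{\mathbb M}
\newcommand{\G}{\mathcal G}
\newcommand{\Cl}{\mathcal C}
\newcommand{\En}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Av}{\mathsf A}
\newcommand{\one}{\mathbf 1}
\newcommand{\0}{\mathbf 0}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}

\title{Scaling Limits for Random Walks on\\ Weight-Dependent Random Connection Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the scaling limit of simple random walk on the infinite cluster of the soft Boolean model, the age-dependent random connection model and continuum scale-free percolation. The result holds in every dimension $d\ge2$ and for every supercritical edge density, except at the marginal values of two explicit exponents. Three kinds of limit occur: Brownian motion, isotropic stable processes, and a self-similar jump process in a Poisson field of hubs, in which the randomness of the graph survives at macroscopic scale. The scaling exponent is in general not the one predicted by the tail of the edge lengths. In particular, the walk is diffusive in an open range of parameters in which its steps have infinite variance.
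\end{abstract}

\section{Introduction and statement of results}

Gracar, Heydenreich, M\"onch and M\"orters \cite{GHMM} studied whether simple random walk on a scale-free geometric random graph returns to its starting point. Behind this lies the question of how the walk moves: how far does it travel in $n$ steps, and which process describes it at large scales? We answer this question for the main models of \cite{GHMM}.

Let $d\ge2$. The vertices of the \emph{weight-dependent random connection model} $\G$ form a unit intensity Poisson process on $\R^d\times(0,1)$. The coordinates of a vertex are its \emph{position} and its \emph{mark}. Independently for all pairs, $(x,s)$ and $(y,t)$ are joined with probability $\rho(g(s,t)|x-y|^d)$. The profile $\rho\colon\R_+\to[0,1]$ is non-increasing, and $\rho(r)r^\delta\to1$ as $r\to\infty$ for some $\delta>1$. In particular, $\rho(r)\asymp1\wedge r^{-\delta}$. For $\gamma\in(0,1)$ and $\beta>0$ we consider the following kernels $g$.
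\begin{itemize}
\item The \emph{sum kernel} $\beta^{-1}(s^{-\gamma/d}+t^{-\gamma/d})^{-d}$ and the \emph{min kernel} $\beta^{-1}(s\wedge t)^\gamma$ give two versions of the soft Boolean model.
\item The \emph{preferential attachment kernel} $\beta^{-1}(s\wedge t)^\gamma(s\vee t)^{1-\gamma}$ gives the age-dependent random connection model.
\item The \emph{product kernel} $\beta^{-1}(st)^\gamma$ gives continuum scale-free percolation.
\end{itemize}
We always assume that $\beta$ exceeds the percolation threshold $\beta_c$, so that $\G$ has a unique infinite cluster $\Cl$, see \cite{GHMM}. The rooted graph $\G_0$ has an additional vertex $\0$ at the origin, with a uniform mark $S$. Let $R\in(0,\infty]$ be the effective resistance from $\0$ to infinity, and put $m=\E[\deg(\0);\0\in\Cl]<\infty$. We condition on $\0\in\Cl$ and write $Y_n$ for the position of simple random walk started at $\0$. Its behaviour is governed by the exponent
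\[
\alpha=\begin{cases}
d\min\{\delta-1,\ \delta(1-\gamma)\}&\text{for the sum and min kernels},\\
d\min\{\delta-1,\ \delta(1-\gamma),\ 1\}&\text{for the preferential attachment kernel},\\
d\min\{\delta-1,\ 1/\gamma-1\}&\text{for the product kernel}.
\end{cases}
\]

One of the limits needs a definition. Let $\Pi=\{(x_i,t_i)\}$ be a unit intensity Poisson process on $\R^d\times(0,\infty)$. For $\kappa>0$ put
\begin{equation}\label{eq:hub}
\En_\Pi(f)=\frac\kappa m\sum_i t_i^{-\gamma\delta}\,\inf_{z}\int_{\R^d}\frac{|f(x)-z|^2}{|x-x_i|^{d\delta}}\dd x,
\end{equation}
with domain $\{f\in L^2(\R^d):\En_\Pi(f)<\infty\}$. The \emph{hub process} is the symmetric Markov process with this Dirichlet form, started at the origin. Its transition kernels are taken to be covariant under shifts of $\Pi$. The singularity in \eqref{eq:hub} forces $z$ to be the value of $f$ at $x_i$. Informally, every jump of the process therefore begins or ends at a point of $\Pi$.

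We say that $Y$ \emph{scales to $X$ with time scale $T_L$} if, for all $t_1,\dots,t_n\ge0$, the law of
\[
L^{-1}\big(Y_{\lfloor t_1T_L\rfloor},\dots,Y_{\lfloor t_nT_L\rfloor}\big)\quad\text{given }\G_0
\]
converges in distribution as $L\to\infty$, as a random probability measure, to the law of $(X_{t_1},\dots,X_{t_n})$. For the hub process we mean the law given $\Pi$. For a deterministic limit law this is convergence in probability. In all cases the annealed finite-dimensional distributions converge.

\begin{theorem}[Scaling limits]\label{thm:main}
Let $d\ge2$ and $\beta>\beta_c$.
\begin{enumerate}
\item[(a)] If $\alpha>2$, then $Y$ scales with $T_L=L^2$ to Brownian motion with covariance $\sigma^2I$, where $0<\sigma<\infty$.
\item[(b)] If $\alpha<2$ and $\gamma\delta<1$, then $Y$ scales with $T_L=L^\alpha$ to the symmetric stable process with L\'evy measure $\frac\kappa m|z|^{-d-\alpha}\dd z$, where
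\[
\kappa=\E\Big[\frac{g(S,S')^{-\delta}}{1+R+R'}\Big]
\]
and $(S',R')$ is an independent copy of $(S,R)$.
\item[(c)] If $\alpha<2$, $\gamma\delta>1$ and $g$ is the product kernel, then $Y$ scales with $T_L=L^\alpha/\log L$ to the symmetric stable process with L\'evy measure $\frac\kappa m|z|^{-d-\alpha}\dd z$, where
\[
\kappa=(d-\alpha)\,\beta^{1/\gamma}\int_0^\infty\rho(v^\gamma)\dd v.
\]
\item[(d)] If $\alpha<2$, $\gamma\delta>1$ and $g$ is any of the other kernels, then $Y$ scales with $T_L=L^\alpha$ to the hub process with
\[
\kappa=\beta^\delta\,\E\Big[\frac{b(S)}{1+R}\Big].
\]
Here $b(s)=s^{-(1-\gamma)\delta}$ for the preferential attachment kernel, and $b\equiv1$ otherwise. Almost surely, $\En_\Pi$ is a densely defined conservative Dirichlet form. For every $t>0$, the law of $X_t$ given $\Pi$ is not deterministic.
\end{enumerate}
In (b)--(d) we have $0<\kappa<\infty$.
\end{theorem}

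\noindent\textbf{Remarks:}
\begin{itemize}
\item \textbf{The exponent.} In the soft Boolean model the length of a typical edge has tail exponent $d\min\{\delta-1,1/\gamma-1\}$. This is smaller than $\alpha$ when $\gamma\delta>1$. For example, if
\[
\delta>1+\tfrac2d\quad\text{and}\quad\tfrac d{d+2}\le\gamma<1-\tfrac2{d\delta},
\]
then the steps have infinite annealed variance and the walk is nevertheless diffusive. For $\delta(d-2)>2$ this range meets the robust regime $\gamma>\delta/(\delta+1)$, in which $\beta_c=0$.

\item \textbf{Recurrence and transience.} The constants in (b) and (d) are positive precisely because $\Cl$ is transient, and this is our only use of earlier results on the walk. For $\beta>\beta_c$, transience holds if $\delta<2$ by \cite[Theorem 1.1]{GHMM}, which covers (b). M\"onch \cite{Mon} proved transience in the weak decay regime. For the sum, min and preferential attachment kernels this includes all parameters with $\delta(1-\gamma)<1$, which covers (d). Recurrence in the planar strong decay regime is proved in \cite{BLM}. For $d=2$ the boundary between (a) and (d) is $\gamma=(\delta-1)/\delta$, the threshold for transience conjectured in \cite{GHMM}.

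\item \textbf{Earlier scaling limits.} For long-range percolation without marks, stable limits are due to Crawford and Sly \cite{CS} and to Berger and Tokushige \cite{BT}, and a quenched Brownian limit is due to Biskup et al.\ \cite{BCKW}. Part (b) is the counterpart of \cite{CS,BT}, where repeated crossings of a long edge also enter the constant. When the steps have finite variance, the convergence in (a), without positivity of $\sigma$, is covered by the method of \cite{KV,DFGW}. We know of no earlier scaling limit for these models with steps of infinite variance. Limits that retain the disorder are familiar in one dimension \cite{FIN}, but the process in (d) appears to be new.

\item \textbf{What is not covered.} We do not treat $\alpha=2$, nor $\gamma\delta=1$ with $\alpha<2$, where we expect further logarithmic corrections. Note that the preferential attachment kernel in $d=2$ has $\alpha=2$ whenever $\delta\ge2$ and $\gamma\le1-1/\delta$. We also leave out $d=1$ and the max kernel of \cite{GHMM}. We claim neither almost sure convergence nor convergence in a Skorokhod topology.
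\end{itemize}

\paragraph{Overview of the paper.}
Section~\ref{sec:model} reduces the theorem to matching upper and lower bounds on energies. Section~\ref{sec:diff} introduces our main tool, which flattens a function around the vertices one at a time, and proves (a). Section~\ref{sec:super} proves (b)--(d). The appendix contains the passage from energies to processes. Constants $c,C$ may change from line to line.

\section{The model at large scales}\label{sec:model}

\paragraph{A coupling of all scales.}
Let $\F_\tau$ be generated by the points of $\Pi$ with $t_i\le\tau$. The graph $\G_L$ has as its vertices the points with $t_i<L^d$. They carry the marks $s_i=t_iL^{-d}$ and are joined independently with probabilities
\[
p_{ij}=\rho\big(g(s_i,s_j)L^d|x_i-x_j|^d\big).
\]
Thus $\G_L$ is a copy of $\G$ shrunk by the factor $L$. Adding a root, which we do not count as a point of $\Pi$, gives a shrunk copy of $\G_0$. For a function $\xi$ of $\G_0$, we write $\xi_L$ for its value on this copy. Put
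\[
a=\gamma\delta,\qquad q=d\delta,\qquad w_i(x)=t_i^{-a}|x-x_i|^{-q}.
\]
For all kernels except the product kernel,
\begin{equation}\label{eq:pbound}
p_{ij}\le CL^{da-q}\,w_i(x_j)\,b(s_j)\qquad\text{if }t_i<t_j.
\end{equation}
In case (d) we have $\alpha=q-da$, and $b$ is integrable because $\delta(1-\gamma)<2/d\le1$.

We write $\M\sum$ for the expected value \emph{per unit volume} of a stationary sum over points or pairs. We freely use the Mecke formula \cite{LP}, and the fact that such a mean does not depend on the endpoint to which a pair is attributed (mass transport).

\begin{lemma}\label{lem:indep}
Let $\xi$ be a function of $\G_0$ and $\Phi$ a function of $\Pi$, one of them bounded and the other integrable. Then $\E[\xi_L\Phi]\to\E\xi\,\E\Phi$.
\end{lemma}
\begin{proof}
By martingale convergence and uniform integrability, we may assume that $\Phi$ is $\F_\tau$-measurable and that $\xi$ depends only on the subgraph spanned by the root and the vertices with marks at least $\eps$. The two are then independent once $\eps L^d>\tau$.
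\end{proof}

\paragraph{Waves and energies.}
Fix $k\in\R^d$. A random complex function on $\R^d$, or on the vertices, is a \emph{wave} if shifting both the configuration and the argument by $v$ multiplies it by $e^{\ii k\cdot v}$. A wave is determined by its value at the origin, respectively the root. We denote this value by the corresponding capital letter.

Let $\nu=\deg(\0)\one\{\0\in\Cl\}/m$, and let $H_L$ be the space of functions of $\Pi$ and the rooted graph $\G_L$ with norm $\|U\|_L^2=\E[\nu_L|U|^2]$. Averaging a wave over the neighbours of the root defines a self-adjoint contraction $P_{L,k}$ on $H_L$. The quadratic form of $T_L(I-P_{L,k})$ is
\[
\En_L(U)=\frac{T_L}{mL^d}\,\M\sum_{e\in E(\Cl)}|\nabla_eu|^2=\frac{T_L}{2m}\,\E\Big[\sum_{y\sim\0}|u_y-u_\0|^2;\,\0\in\Cl\Big].
\]
Waves given only on $\Cl$ are extended by zero.

We now define the limit objects. In cases (a)--(c), let $H=\mathbb C$ and $\En(F)=\psi(k)|F|^2$, where $\E e^{\ii k\cdot X_t}=e^{-t\psi(k)}$ for the claimed limit $X$. In case (d), let $H$ be the space of square integrable functions of $\Pi$ and
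\[
\En(F)=\frac\kappa m\,\M\sum_i\inf_z\int w_i|f-z|^2.
\]
Define $\En^\eps$ in the same way, keeping only the points with $\eps\le t_i\le1/\eps$ and integrating only over $\eps\le|x-x_i|\le1/\eps$. By Fatou's lemma the forms $\En^\eps$ are lower semicontinuous. They increase to $\En$ as $\eps\downarrow0$, so $\En$ is closed.

Call $\Phi\in H$ \emph{smooth} if it is bounded, $\F_\tau$-measurable for some $\tau$, and its wave has a deterministic Lipschitz constant. Conditional expectation and convolution in space show that every bounded element of $H$ is a bounded limit in probability of smooth ones.

\paragraph{A criterion for convergence.}
For uniformly bounded $U_L\in H_L$ and bounded $F\in H$, write $U_L\to F$ if $\|U_L-F\|_L\to0$. Write $U_L\rightharpoonup F$ if $\E[\nu_LU_L\bar\Phi]\to\E[F\bar\Phi]$ for all bounded $\Phi\in H$. The following version of Mosco convergence \cite{Mos,KS} is proved in the appendix.

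\begin{proposition}\label{prop:crit}
Suppose that, for every $k$,
\begin{itemize}
\item[\rm(D)] the domain of $\En$ is dense in $H$;
\item[\rm(L)] if $U_L\rightharpoonup F$ along a sequence, then $\liminf\En_L(U_L)\ge\En(F)$ along it;
\item[\rm(U)] for every bounded $F\in H$ there are $U_L\to F$ with $\limsup\En_L(U_L)\le\En(F)$.
\end{itemize}
Then $Y$ scales to $X$. In case (d), the assertions on $\En_\Pi$ and on the law of $X_t$ hold as well.
\end{proposition}

In proving (L) we may assume that the energies are bounded. The weight $\nu$ can then be replaced by any other, as in two-scale convergence \cite{ZP}.

\begin{lemma}\label{lem:equi}
Let $U_L\rightharpoonup F$ with $\sup_L\En_L(U_L)<\infty$. Let $\xi$ be an integrable function of $\G_0$ that vanishes when $\0\notin\Cl$. Then $\E[\xi_LU_L\bar\Phi]\to\E\xi\,\E[F\bar\Phi]$ for all bounded $\Phi\in H$.
\end{lemma}
\begin{proof}
We may take $\Phi$ smooth. The functions $\xi$ for which the claim holds form a closed subspace of $L^1(\{\0\in\Cl\})$ containing $\nu$. The function $v=u\bar\phi$ is stationary, and $\E\sum_{y\sim\0}|v_y-v_\0|\to0$ because $T_L\to\infty$ and $\phi$ is Lipschitz. By mass transport, the subspace therefore contains $\sum_{y\sim\0}(\zeta_\0-\zeta_y)$ for every bounded stationary function $\zeta$ on $\Cl$.

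A bounded $\zeta$ that annihilates all these functions is constant along edges. By uniqueness of $\Cl$ and ergodicity it is deterministic. If it also annihilates $\nu$, it is zero. The Hahn--Banach theorem completes the proof.
\end{proof}

\section{Diffusive behaviour}\label{sec:diff}

\subsection{Flattening around the vertices}\label{sec:flat}

A function of small energy must be nearly constant around every vertex with a small mark. The regions concerned overlap on all scales. We construct such functions by reading $t_i$ as the arrival time of point $i$ and flattening the current function around each point as it arrives.

Given a value $z_i$ at point $i$, put $e_i(f)=\int w_i|f-z_i|^2$. Put also
\[
Q_r(f)=\int(r+|x|)^{-q}\,\E|f(x)-f(0)|^2\dd x.
\]
An \emph{$i$-weight} is a positive function $W$ on $\R^d\setminus\{x_i\}$ with $|\nabla\log W(x)|\le(q+1)/|x-x_i|$. Let $\theta(v)=\min\{1,(2-|v|)^+\}$. For a $\frac14$-Lipschitz function $h\ge0$, define the local average
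\[
\Av_hf(x)=\int\theta(v)f(x+h(x)v)\dd v\Big/\!\int\theta .
\]
For $|v|\le2$ the map $x\mapsto x+h(x)v$ is injective with Jacobian at least $\frac12$. If $h\le\frac14|\cdot-x_i|$, it changes the distance to $x_i$ by a factor in $[\frac12,\frac32]$. For such $h$, every $i$-weight $W$ and every $\varphi\ge0$, we thus have
\begin{equation}\label{eq:avg}
\int W(x)\int_{|v|\le2}\varphi(x+h(x)v)\dd v\dd x\le C\int W\varphi.
\end{equation}
For $W\equiv1$ this holds without the restriction $h\le\frac14|\cdot-x_i|$.

\paragraph{The construction.}
Fix a time interval $[\tau,\tau']\subset(0,\infty)$ and a non-increasing function $r$ on it with $0<r(t)\le\eta t^{-1/d}$. We start from an $\F_\tau$-measurable function $f_\tau\in H^1_{\rm loc}(\R^d)$ and $\F_\tau$-measurable values $z_i$ for $t_i\le\tau$. We use two kinds of initial data: either they are waves, or $f_\tau(x)=x$ and the points with $t_i\le\tau$ are deleted. In both cases the moduli of all differences below are stationary. Let
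\[
h_t(x)=\min\Big\{r(t),\ \tfrac14\min_{t_i<t}|x-x_i|\Big\}.
\]
When point $j$ arrives, at time $t=t_j$, we put
\[
z_j=\Av_{h_t}f_{t-}(x_j),\qquad\theta_j=\theta\Big(\frac{\cdot-x_j}{h_t(x_j)}\Big),\qquad f_t=(1-\theta_j)f_{t-}+\theta_jz_j.
\]
A \emph{chain} is a sequence of points with decreasing arrival times in which consecutive balls $B(x_j,4r(t_j))$ overlap. The expected number of chains with $n$ steps from a given point is at most
\begin{equation}\label{eq:chain}
\frac1{n!}\Big(C\int_\tau^{\tau'}r^d\Big)^n.
\end{equation}
So each update depends on finitely many earlier ones, and the construction is well defined.

\begin{lemma}\label{lem:flat}
If $\eta$ is small enough, the following hold for $t\in[\tau,\tau']$ with $C=C(d,a,q)$.
\begin{enumerate}
\item[\rm(i)] $\E|\nabla f_t(0)|^2\le\exp(C\int_\tau^tr^d)\,\E|\nabla f_\tau(0)|^2$.
\item[\rm(ii)] If $t\ge t'=t_i\vee\tau$ and $W$ is an $\F_{t'}$-measurable $i$-weight, then
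\[
\E\Big[\int W|f_t-z_i|^2\,\Big|\,\F_{t'}\Big]\le3\int W|f_{t'}-z_i|^2.
\]
\item[\rm(iii)] With $\ell=\tau^{-1/d}$, we have $\ell^{d-q}\,\E|f_t(0)-f_\tau(0)|^2+Q_\ell(f_t)\le CQ_\ell(f_\tau)$.
\item[\rm(iv)] $\displaystyle\M\sum_{\tau<t_j\le t}e_j(f_t)\le C\int_\tau^ts^{-a}Q_{r(s)}(f_s)\dd s+C\,\M\sum_{t_i\le\tau}(t_i/\tau)^ae_i(f_\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $G(t)$ be the left side, and assume $G(\tau)<\infty$. By the Poincar\'e inequality, the update at $j$ increases the Dirichlet integral over any set by at most $C\int_{B(x_j,2r(t_j))}|\nabla f_{t_j-}|^2$. Iterating this along chains and using \eqref{eq:chain} shows that $G$ is bounded. The Mecke formula now gives $G(t)\le G(\tau)+C\int_\tau^tr^dG$, and Gronwall's lemma applies.

(ii) The update at $j$ is a Markov operator which is symmetric with respect to Lebesgue measure. It moves a particle at $Z$, with probability $\theta_j(Z)$, to a position with density $\theta_j/\int\theta_j$. Let $Z_t^y$ be such a particle, started at $y$ at time $t'$. By Jensen's inequality and symmetry, the left side of (ii) is at most
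\begin{equation}\label{eq:particle}
\int|f_{t'}(y)-z_i|^2\,\E[W(Z_t^y)\mid\F_{t'}]\dd y.
\end{equation}
Suppose the particle is at distance $D$ from $x_i$. Any update that can move it has radius $h_t(x_j)\le r(t)\wedge D$. Such updates occur at rate at most $C(r(t)\wedge D)^d$, and they change $D$ by a factor of at most $3$. Hence, if $|\nabla\log\tilde W|\le(q+2)/|\cdot-x_i|$, the drift of $\tilde W(Z_t)$ is at most $C_1\tilde W(Z_t)(r(t)\wedge D)^{d+1}/D$. Put
\[
K_t(D)=\int_t^{\tau'}\frac{(r(s)\wedge D)^{d+1}}D\dd s\le(d+1)\eta^d,
\]
and note that $|D\,\partial_DK_t|\le dK_t$. If $C_1d(d+1)\eta^d\le1$, it follows that $W(Z_t)\exp(C_1K_t(|Z_t-x_i|))$ is a supermartingale. So the conditional expectation in \eqref{eq:particle} is at most $3W(y)$.

(iii) Use \eqref{eq:particle} with $J(x)=(\ell+|x|)^{-q}$ in place of $W$ and $f_\tau(0)$ in place of $z_i$. The relative drift of $J(Z_t)$ is at most $Cr(t)^{d+1}/\ell$, which has bounded integral. Thus $\E\int J|f_t-f_\tau(0)|^2\le CQ_\ell(f_\tau)$. Since $\int J\asymp\ell^{d-q}$, both bounds follow from the triangle inequality and stationarity.

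(iv) By (ii) it suffices to bound the energies at birth. Write $t=t_j$ and $h=h_t(x_j)$. Then
\[
e_j(f_t)\le t^{-a}\int_{|x-x_j|>h}|x-x_j|^{-q}|f_{t-}(x)-z_j|^2\dd x.
\]
Call $j$ \emph{free} if $h=r(t)$. For $|x-x_j|>h$ and $|x'-x_j|\le2h$ we have $h+|x-x'|\le4|x-x_j|$. By Jensen's inequality and the Mecke formula, the free points therefore contribute at most $C\int s^{-a}Q_{r(s)}(f_s)\dd s$.

If $j$ is not free, then $h=\frac14|x_j-x_i|$ for an earlier point $i$, its \emph{parent}. On the domain of integration $|x-x_i|\le5|x-x_j|$. Moreover,
\[
h^{d-q}|z_j-z_i|^2\le C\int_{B(x_j,2h)}|x-x_i|^{-q}|f_{t-}(x)-z_i|^2\dd x.
\]
Hence $e_j(f_t)\le C(t_i/t)^ae_i(f_{t-})$. Children of $i$ arrive at rate at most $C\eta^d/t$. By (ii), the sum of their energies at birth has conditional mean at most
\[
C\eta^d\Big(\frac{t_i}{t_i\vee\tau}\Big)^ae_i(f_{t_i\vee\tau}).
\]
Every point descends in finitely many steps from a free point or an initial one. Take $C\eta^d\le\frac12$ and sum over generations.
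\end{proof}

The continuum energies control the energy of the values $z_j$ on the graph. Indeed, the Mecke formula and \eqref{eq:avg} give, for weights $W_i$ as in (ii) and any function $\varphi\ge0$,
\begin{equation}\label{eq:sample}
\M\sum_{\tau<t_j<\tau'}\ \sum_{t_i<t_j}\varphi(t_j)W_i(x_j)|z_j-z_i|^2\le C\int_\tau^{\tau'}\varphi(t)\Big(\M\sum_{t_i<t}\int W_i|f_t-z_i|^2\Big)\dd t.
\end{equation}

\subsection{Convergence to Brownian motion}

Let $\alpha>2$. We work on the unscaled graph, where waves have frequency $k/L$. A \emph{deformation} is a map $\Psi_x=x+\chi_x$ from the vertices to $\R^d$ with $\chi$ stationary. For an antisymmetric stationary field $J$ on the edges, put $\|J\|^2=m^{-1}\E[\sum_{y\sim\0}|J_{\0y}|^2;\0\in\Cl]$. We define
\[
\sigma^2=d^{-1}\inf_\Psi\|\nabla\Psi\|^2.
\]

\begin{proposition}\label{prop:finite}
If $\alpha>2$, then $\sigma<\infty$.
\end{proposition}
\begin{proof}
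For the product kernel take $\chi=0$. Since $\delta>1+2/d$, the squared norm is at most $C\,\E g(S,S')^{-1-2/d}$, which is finite because $\gamma(1+2/d)<1$.

For the other kernels $q>d+2$ and $da<q-2$. We may assume that $b$ is integrable. Indeed, for the preferential attachment kernel $d\ge3$, and increasing $\gamma$ until $2/d<\delta(1-\gamma)<1$ only adds edges. Run the construction from $f_\tau(x)=x$ with $\tau'=1$ and $r(t)=\eta t^{-a/(q-2)}$. As $\int_0^1r^d<\infty$, Lemma~\ref{lem:flat}(i) bounds $\E|\nabla f_t(0)|^2$ uniformly in $t$ and $\tau$. Therefore
\[
t^{-a}Q_{r(t)}(f_t)\le Ct^{-a}r(t)^{d+2-q}\le Cr(t)^d.
\]
By \eqref{eq:pbound} with $L=1$, \eqref{eq:sample} and Lemma~\ref{lem:flat}(iv), the mean $\M\sum_{\tau<t_i<t_j<1}p_{ij}|z_i-z_j|^2$ is bounded uniformly in $\tau$. The bound \eqref{eq:chain} remains summable for $\tau=0$, so each $z_j$ is eventually constant as $\tau\downarrow0$. The limits form a deformation, and Fatou's lemma applies.
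\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
We show $\sigma>0$ in Section~\ref{sec:pos}. Here we verify (U) and (L) with $\psi(k)=\frac12\sigma^2|k|^2$. The gradients $\nabla\Psi$ of finite norm form a non-empty affine space. Let $J$ be the element of least norm in its closure. Every component of $J$ is orthogonal to all square integrable gradients of stationary functions. Together with isotropy this gives, for every $\Psi$ with $\|\nabla\Psi\|<\infty$,
\[
\sum_{y\sim\0}J_{\0y}=0,\qquad\|k\cdot J\|^2=\frac{\E\xi}m=\sigma^2|k|^2,\quad\text{where }\xi=\one\{\0\in\Cl\}\sum_{y\sim\0}(k\cdot J_{\0y})\,k\cdot(\Psi_y-\Psi_\0).
\]
Let $v_x=Fe^{\ii k\cdot\Psi_x/L}$. Then $V\to F$ and $\En_L(V)\le\frac12|F|^2\|k\cdot\nabla\Psi\|^2$. Letting $\nabla\Psi\to J$ proves (U).

For (L), fix $\Psi$ and put $\zeta_{xy}=\frac\ii2(k\cdot J_{xy})(v_x+v_y)$ on the edges of $\Cl$. Expanding $|L\nabla u-\zeta|^2\ge0$ and using mass transport gives
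\[
\En_L(U_L)\ge-\frac2m\Re\E\Big[U_L\,L\sum_{y\sim\0}\bar\zeta_{\0y}\Big]-\frac12\sigma^2|k|^2|F|^2.
\]
As $J$ has no divergence, we may replace $v_\0+v_y$ by $v_y-v_\0$ in the sum. Dominated convergence then yields $L\sum_y\zeta_{\0y}\to-\frac12F\xi$ in $L^1$. By Lemma~\ref{lem:equi}, the first term on the right tends to $\sigma^2|k|^2|F|^2$.
\end{proof}

\subsection{Positivity of the diffusion constant}\label{sec:pos}

We adapt the renormalisation of Grimmett and Marstrand \cite{GM}. Vertices with small marks serve as seeds, as large balls do in the work of Dembin and Tassion \cite{DT} on the Boolean model.

\begin{lemma}\label{lem:cross}
There are $\ell,c>0$ such that the following holds with probability tending to one as $n\to\infty$. The $5\ell$-neighbourhood of $[0,n\ell]^2\times\{0\}^{d-2}$ contains $cn$ disjoint paths, with edges of length at most $12\ell$, along which the first coordinate passes from below $\ell$ to above $(n-1)\ell$.
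\end{lemma}

This implies $\sigma>0$. Let $\Psi=x+\chi$ have $\|\nabla\Psi\|<\infty$, and redefine it on each finite cluster as the barycentre of that cluster. Let $\chi^K$ be the projection of $\chi$ onto the ball of radius $K$. Along each of the paths, $x+\chi^K$ changes by at least $(n-2)\ell-2K$. The region has volume of order $n^2$. Hence $\M\sum_{|e|\le12\ell}|\nabla_e(x+\chi^K)|\ge c'$, with $c'>0$ independent of $K$ and $\Psi$. Let $K\to\infty$, using dominated convergence, and apply the Cauchy--Schwarz inequality.

\begin{proof}[Proof of Lemma~\ref{lem:cross}]
By scaling, the model still percolates with some vertex intensity $\lambda\in(\frac12,1)$. For a finite vertex set $A$, let $\varphi_A(z,t)$ be the probability that a vertex $(z,t)$ has a neighbour in $A$.

\emph{Step 1: seeds.} Let $\eps>0$. Since $g(s,t)\le Cs^\gamma$, there is $s_0$ such that, at intensity $\lambda$, the vertex $(0,s_0)$ is connected to infinity with probability greater than $1-\eps$. Vertices with marks at most $s_0$ are called \emph{seeds}. Let $A$ be the cluster of $(0,s_0)$ inside $B(0,N)$. Write $I_N$ and $I_N'$ for the integrals of $\varphi_A$ over $\{|z|>N\}$ and over $\{N<|z|<3N\}$. Given the graph in $B(0,N)$, the whole cluster equals $A$ with probability $e^{-\lambda I_N}$. By L\'evy's zero-one law, $I_N\to\infty$ on the event that the cluster is infinite.

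We claim that $I_N'\ge c\min\{I_N,N^d\}$. For $|z|\ge2N$,
\[
\varphi_A(z,t)\asymp1\wedge\big(v(t)|z|^{-d}\big)^\delta,\qquad\text{where }v(t)^\delta=\sum_{(x,s)\in A}g(s,t)^{-\delta}.
\]
For fixed $t$, the integral over $|z|\ge2N$ has order $\min\{v,v^\delta N^{d-q}\}$. The integral over $2N\le|z|\le3N$ has order $\min\{N^d,v^\delta N^{d-q}\}$. These agree where $v\le N^d$. If $v\ge N^d$ everywhere, then $I'_N\ge cN^d$. Otherwise choose $t_0$ with $v(t_0)=N^d$. The function $v$ is non-increasing, and $t^{\gamma'}v(t)$ is non-decreasing for $\gamma'=\gamma\vee(1-\gamma)$. Thus $\int_0^{t_0}v\le t_0N^d/(1-\gamma')$, which proves the claim.

As $\varphi_A$ is non-increasing in the mark, $A$ has no seed as a neighbour in the annulus with conditional probability at most $e^{-\lambda s_0I_N'}$. For large $N$ the expectation of this is at most $2\eps$. Cover the annulus by $C(d)$ balls of radius $N/100$ with centres in the annulus, and apply the FKG inequality \cite[Section 2]{GHMM} and isotropy. We obtain $\ell\in[N,3N]$ with the following property, where $\eps_1=(2\eps)^{1/C(d)}$.
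\begin{quote}
If $|x'-x|=\ell$, then a seed at $x$ is connected inside $B(x,3\ell)$ to a seed in $B(x',\ell/100)$ with probability at least $1-\eps_1$.
\end{quote}

\emph{Step 2: moves.} Take a base process of intensity $\lambda$ and $M$ independent layers of intensity $\lambda'=(1-\lambda)/(2M)$, with $M=M(d)$ fixed below. We grow a finite set $K$ of explored vertices. A \emph{move} from a seed of $K$ at $x$ towards $x'$ uses a layer not yet inspected in $B=B(x,3\ell)$. It adds to $K$ the points of this layer in $B$ that are adjacent to $A=K\cap B(x,9\ell)$. It then adds all unexplored base points connected to these through unexplored base points in $B$. The move succeeds if it finds a \emph{target}, that is, a seed in $B(x',\ell/100)$.

Only vertices of $A$ have been searched for base neighbours in $B$. So the unexplored base points in $B$ are conditionally Poisson with intensity at least $\lambda(1-\varphi_A)$. Consider the graph on a Poisson process in $B$ with exactly this intensity. Let $Z$ be the integral over $B\times(0,1)$ of $\varphi_A$ times the conditional probability that an added point is a target or is adjacent to a component containing one. In the model of intensity $\lambda$, the last neighbour of $A$ on a path from $x$ to a target is a point of this kind. Step 1 therefore gives $\E e^{-\lambda Z}\le\eps_1$. By monotonicity and Jensen's inequality, the move fails with conditional probability at most $\E e^{-\lambda'Z}\le\eps_1^{\lambda'/\lambda}$.

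\emph{Step 3: exploration.} Call $v\in\{0,\dots,n\}^2$ \emph{reached} if $K$ contains a seed within distance $\ell/10$ of $\ell v$. First test each site on the left side by looking for such a seed in a fresh layer, and put the seeds found into $K$. Then test, one at a time and each at most once, the lattice edges from a reached site $v$ to an unreached site $v'$. If the seed of $v$ is at $x$, choose $x'$ at distance $\ell$ from both $x$ and $\ell v'$. Make two successive moves, with displacements $x'-x$ and $\ell v'-x'$. If both succeed, then $v'$ is reached.

A periodic assignment of $M(d)$ layers supplies a fresh layer for every move. For small $\eps$ and large $N$, each test fails with arbitrarily small conditional probability. If the right side is not reached, then a dual path of at least $n$ failed tests separates it from the left. By the Peierls argument this has probability at most $e^{-n}$. Every vertex of $K$ is connected to an initial seed by edges of length at most $12\ell$. So, at intensity $(1+\lambda)/2$, there is a path as in the lemma with probability at least $1-e^{-n}$.

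If there are fewer than $cn$ disjoint paths at intensity one, then by Menger's theorem at most $cn$ vertices block all of them. Thinning to intensity $(1+\lambda)/2$ removes these vertices with probability at least $((1-\lambda)/2)^{cn}$. Hence the event has probability at most $e^{-n}((1-\lambda)/2)^{-cn}$, which tends to zero for small $c$.
\end{proof}

\section{Superdiffusive behaviour}\label{sec:super}

\subsection{Long edges in series with local resistances}

In cases (b) and (d), the energy is carried by a sparse set of macroscopic edges. Current through such an edge must also pass through the neighbourhoods of its endpoints. As for small holes in a perforated domain \cite{CM}, this effect is measured by capacities.

Fix $\eps>0$. A vertex of $\G_L$ is \emph{light} if $s_i\ge\eps$, and a \emph{hub} if $\eps\le t_i\le1/\eps$. A pair at distance between $\eps$ and $1/\eps$ is \emph{principal} if both vertices are light, in case (b), or if it consists of a hub $i$ and a light vertex $j$, in case (d). Uniformly over principal pairs,
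\begin{equation}\label{eq:pasym}
T_Lp_{ij}\sim\begin{cases}L^{-d}g(s_i,s_j)^{-\delta}|x_i-x_j|^{-q}&\text{in case (b)},\\ \beta^\delta w_i(x_j)b(s_j)&\text{in case (d)}.\end{cases}
\end{equation}
We abbreviate
\[
\mathcal S[y_e]=\frac{T_L}{mL^d}\,\M\sum_{e\text{ principal pair}}p_e\,y_e,
\]
so that $\mathcal S[1]\le C_\eps$. Let $R_e$ be the sum, over the light endpoints of $e$, of their effective resistances to infinity.

\begin{lemma}\label{lem:lower}
Let $u$ be uniformly bounded waves. Let $\zeta$ be a bounded antisymmetric wave on principal pairs that depends only on $\Pi$. Then, as $L\to\infty$,
\[
\En_L(U)\ge\mathcal S\Big[\frac{2\Re(\bar\zeta_e\nabla_eu)-|\zeta_e|^2}{1+R_e}\Big]-o(1).
\]
\end{lemma}
\begin{proof}
Let $\mathcal B$ be generated by $\Pi$ and the non-principal edges. Given $\mathcal B$, the edge indicators $\one_e$ of the principal pairs are independent. Let $\mu_x$ be the sum of $p_e$ over the principal pairs containing $x$. For $\Lambda>0$ and finitely supported $v$, put
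\[
B(v)=\sum_{e\text{ non-principal edge}}|\nabla_ev|^2+\Lambda\sum_x\mu_x|v_x|^2,\qquad c_x=\inf\{B(v):v_x=1\}.
\]
For real $v$ we have $B(v)\ge B(v^+)+B(v^-)$. It follows that $|\nabla_ev|^2\le r_eB(v)$ for all $v$, where $r_e=1/c_x+1/c_y$ for $e=\{x,y\}$.

Let $y_e=\zeta_e/(1+r_e)$ and consider the functional $l(v)=\sum_e(\one_e-p_e)\bar y_e\nabla_ev$, summed over the principal pairs in a large cube $\Gamma$. Its terms are conditionally centred and independent. So its dual norm with respect to $B$ satisfies $\E[\|l\|^2\mid\mathcal B]\le\sum_ep_e|y_e|^2r_e$. Now apply the pathwise inequalities
\[
B(v)+2\Re l(v)\ge-\|l\|^2,\qquad|\nabla_ev|^2\ge2\Re(\bar y_e\nabla_ev)-|y_e|^2
\]
to $v=u\one_\Gamma$. Take expectations, divide by $|\Gamma|$ and let $\Gamma\uparrow\R^d$. The expected number of edges leaving $\Gamma$ is $o(|\Gamma|)$, so we obtain
\[
\En_L(U)+C_\eps\Lambda\ge\mathcal S\Big[\frac{2\Re(\bar\zeta_e\nabla_eu)-|\zeta_e|^2}{1+r_e}\Big].
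\]
It remains to replace $r_e$ by $R_e$ for fixed $\Lambda$, and then to let $\Lambda\downarrow0$. At a hub, $c_i\ge\Lambda\mu_i\to\infty$ in probability, since $\mu_i$ has order $L^{d-\alpha}$. So it suffices to show that $c_\0\to1/R$ in probability, when $c_\0$ is computed for all $L$ on the same unscaled graph $\G_0$.

The upper bound holds because $\mu_x\to0$ in probability at each fixed vertex. For the lower bound, choose a $\mathcal B$-measurable real $v$ with $v_\0=1$ and $B(v)\le c_\0+1/L$. If $R<\infty$, let $\iota$ be the unit current from $\0$ to infinity. With sums over principal edges on the right,
\[
1=\sum_e\iota_e\nabla_ev\le\sqrt{R\,B(v)}+\Big(\sum\iota_e^2\Big)^{1/2}\Big(\sum|\nabla_ev|^2\Big)^{1/2}.
\]
The first sum on the right tends to zero, as principal edges have unscaled length at least $\eps L$. The second has conditional mean at most $2B(v)/\Lambda$ and is therefore tight.
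\end{proof}

For the converse we localise the resistances, measuring distances in the unscaled graph. Consider the functions that equal $1$ at $x$ and vanish at every vertex that lies outside $B(x,n)$ or has a neighbour there. Let $1/R_x^n$ be their least energy, with $R_x^n=0$ if there is no such function. Then $R^n:=R^n_\0\uparrow R$. Let $R_e^n$ be the sum of $R_x^n$ over the light endpoints of $e$, computed in the graph without $e$. Let $\En_L^{\rm np}$ be defined like $\En_L$, but with the sum over all non-principal edges.

\begin{lemma}\label{lem:upper}
Let $u$ be uniformly bounded waves on all vertices that depend only on $\Pi$. For every $n$ there are waves $\tilde u$ with $|\tilde u|\le3\sup|u|$, $\P(\tilde U\ne U)\to0$ and
\[
\En_L(\tilde U)^{1/2}\le\En_L^{\rm np}(U)^{1/2}+\mathcal S\Big[\frac{|\nabla_eu|^2}{1+R_e^n}\Big]^{1/2}+o(1).
\]
\end{lemma}
\begin{proof}
Call a principal edge \emph{isolated} if its light endpoints are at unscaled distance more than $2n$ from those of all other principal edges. By the Mecke formula, the expected fraction of principal edges that are not isolated tends to zero.

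At each light endpoint $x$ of an isolated edge $e$ with $R^n_x>0$, add to $u$ a multiple of the minimiser for $R^n_x$. The gradients of these corrections have disjoint supports, apart from the edge $e$ that they are attached to. By the series law, the multiples can be chosen with modulus at most $|\nabla_eu|$ such that $|\nabla_e\tilde u|^2$ and the energy of the corrections off $e$ add up to $|\nabla_eu|^2/(1+R_e^n)$. The triangle inequality gives the claim, since $R^n_e$ does not depend on the state of $e$. The root is affected only if a principal edge ends within unscaled distance $n$ of it.
\end{proof}

\subsection{Stable limits}

Here $\psi(k)=\frac\kappa m\int(1-\cos k\cdot z)|z|^{-d-\alpha}\dd z$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
We have $q=d+\alpha$. Also $\E g(S,S')^{-\delta}<\infty$ for all four kernels, because $\gamma\delta<1$ and $\delta<2$. Let $f(x)=Fe^{\ii k\cdot x}$.

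For (L), apply Lemma~\ref{lem:lower} with $\zeta=\nabla f$. By mass transport,
\[
\mathcal S\Big[\frac{\bar\zeta_e\nabla_eu}{1+R_e}\Big]=\frac{\bar F}m\,\E\Big[U_L\sum_{y:\{\0,y\}\text{ principal}}\frac{T_Lp_{\0y}(1-e^{-\ii k\cdot y})}{1+R_\0+R_y}\Big].
\]
By \eqref{eq:pasym} and the ergodic theorem, the inner sum differs by $o(1)$ in $L^1$ from
\[
\xi_L\int_{\eps\le|z|\le1/\eps}\frac{1-\cos k\cdot z}{|z|^{d+\alpha}}\dd z,\qquad\text{where }\xi=\E\Big[\frac{g(S,S')^{-\delta}\one\{S,S'\ge\eps\}}{1+R+R'}\,\Big|\,S,R\Big].
\]
By Lemma~\ref{lem:equi}, the expression converges to $|F|^2\psi_\eps(k)$, where $\psi_\eps(k)\uparrow\psi(k)$ as $\eps\downarrow0$. The term with $|\zeta_e|^2$ has the same limit. This proves (L).

For (U), apply Lemma~\ref{lem:upper} to $u=f$. The first line of \eqref{eq:pasym} is an upper bound for all pairs, up to a constant. As $g^{-\delta}|z|^{-d-\alpha}(1\wedge|z|^2)$ is integrable, $\En_L^{\rm np}(U)\to0$ as $\eps\downarrow0$, uniformly in $L$. The neighbourhoods of the endpoints of a principal pair, in the graph without that pair as an edge, converge to two independent copies of $\G_0$. So the second term in Lemma~\ref{lem:upper} has square asymptotically at most $|F|^2\psi(k)$, with $R^n$ in place of $R$ in the definition of $\kappa$. Let $\eps\downarrow0$ and $n\to\infty$ sufficiently slowly with $L$.
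\end{proof}

For the product kernel with $\gamma\delta>1$, both endpoints of a typical macroscopic edge have small marks. Local resistances then play no role, but of order $\log L$ dyadic classes of marks contribute.

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
We have $d/\gamma=d+\alpha$ and $\gamma>\frac12$.

\emph{Upper bound.} On $\G_L$ let $u(x)=F\chi(x)e^{\ii k\cdot x}$, where
\[
\chi(x)=1\wedge\operatorname{dist}\Big(x,\bigcup_{t_i\le\eps}B\big(x_i,t_i^{-1/(2d)}\big)\Big).
\]
The function $\chi$ is $1$-Lipschitz, and it equals $1$ on a given unit ball except with probability $C\sqrt\eps$. A point with $t_i\le\eps$ has on average at most $CL^{d-\alpha}t_i^{-1+\alpha/(2d)}$ neighbours outside its ball. So the edges at these points contribute $O(1/\log L)$ to $\En_L(U)$.

The remaining edges are independent of $\chi$. Substitute $st=vL^{-d/\gamma}$ for the product of their marks. Their contribution is then at most
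\[
\frac1{2m}\int\E|u(z)-u(0)|^2\int_0^\infty\rho(\beta^{-1}v^\gamma|z|^d)\,\frac{\log^+(vL^{d-\alpha}\eps^{-2})}{\log L}\dd v\dd z.
\]
The inner integral tends to $\kappa|z|^{-d-\alpha}$ and is at most $C_\eps|z|^{-d-\alpha}(1+|\log|z||)$. Moreover, $\E|u(z)-u(0)|^2\le|F|^2|e^{\ii k\cdot z}-1|^2+C\sqrt\eps(1\wedge|z|^2)$. Letting $L\to\infty$ and then $\eps\downarrow0$ proves (U).

\emph{Lower bound.} We work on the unscaled graph and put $V(s)=\E[U_L\mid S=s]$. We first claim that, for small $\eps>0$,
\begin{equation}\label{eq:trace}
\frac1s\int_s^{2s}|V-F|\to0\quad\text{uniformly for }L^{-d(1-\eps)}\le s\le L^{-\alpha}.
\end{equation}
Say that a probability density has \emph{level} $s$ if it is supported on $[s,2s]$ and bounded by $3/s$. Let $\pi,\pi'$ have levels $s\le t$, and put $r=(st)^{-\gamma/d}$. Give an oriented edge $(x,y)$ the weight
\[
\omega_{xy}=\frac{\pi(s_x)\pi'(s_y)\one\{|x-y|\le r\}}{|B(0,r)|\,p_{xy}}\le Cr^\alpha.
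\]
Given $S$, the neighbours of the root form a Poisson process. By its variance formula, $\sum_y\omega_{\0y}$ and $\sum_y\omega_{y\0}$ are within $C(sr^d)^{-1/2}$ of $\pi(S)$ and $\pi'(S)$ in $L^1$. Since $\E\sum_{y\sim\0}|u_y-u_\0|^2\le C/T_L$, mass transport and the Cauchy--Schwarz inequality give
\[
\Big|\int V\pi-\int V\pi'\Big|\le C\Big((r^\alpha/T_L)^{1/2}+r/L+(sr^d)^{-1/2}\Big).
\]
Choose $\vartheta<1$ with $1<\gamma(1+\vartheta)<1/(1-\eps)$ and take $t=s^\vartheta$. For $s\ge L^{-d(1-\eps)}$, the right side is then at most $C(L^{-c}+s^c)$.

Iterate this, with uniform densities, until the level lies in $[s_*,s_*^\vartheta]$ for a small fixed $s_*$. It takes $O(\log\log L)$ steps, with total error $o(1)+Cs_*^c$. The uniform densities $\pi'$ at these last levels form a compact subset of $L^1$. So Lemma~\ref{lem:equi} gives $\int V\pi'\to F\,\E[\pi'(S);\0\in\Cl]$ uniformly over them. Also $\P(\0\in\Cl\mid S=s)\to1$ as $s\downarrow0$. Letting $s_*\downarrow0$, we find that $\int(V-F)\pi\to0$ uniformly over all $\pi$ with levels as in \eqref{eq:trace}. Every real function on $[s,2s]$ bounded by $1/s$ is a combination of two such densities with bounded coefficients. This proves \eqref{eq:trace}.

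Now keep only the edges of length at most $L/\eps$ whose marks satisfy $s,t\ge L^{-d(1-\eps)}$ and $st\le L^{-d/\gamma}/\eps$. Let $Z=\sum_y(1-e^{-\ii k\cdot y/L})$, summed over such edges $\{\0,y\}$. Expanding $|\nabla u-F\nabla e^{\ii k\cdot x/L}|^2\ge0$ on these edges gives
\[
\En_L(U_L)\ge\frac{T_L}m\Big(|F|^2\,\E Z+2\Re\big(\bar F\,\E[(U_L-F)Z]\big)\Big).
\]
Given $S=s$, the modulus of the mean of $Z$ and its variance are at most $C_\eps L^{-\alpha}/s$. They vanish unless $L^{-d(1-\eps)}\le s\le L^{-\alpha-d\eps}/\eps$. Together with \eqref{eq:trace}, this yields $\E[(U_L-F)Z]=o(L^{-\alpha}\log L)$. Finally, the substitution used for the upper bound gives
\[
T_L\,\E Z\to(d-\alpha-2d\eps)\int_{|z|\le1/\eps}(1-\cos k\cdot z)\int_0^{1/\eps}\rho(\beta^{-1}v^\gamma|z|^d)\dd v\dd z.
\]
The right side tends to $m\psi(k)$ as $\eps\downarrow0$, which proves (L).
\end{proof}

\subsection{The hub process}

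We now prove Theorem~\ref{thm:main}(d), so $a>1$ and $0<\alpha=q-da<2$.

\paragraph{Proof of (L).}
Let $\Phi$ be smooth. For a hub $i$, let $[\phi]_i$ be the $w_i$-weighted mean of $\phi$ over the annulus $\eps\le|x-x_i|\le1/\eps$. Apply Lemma~\ref{lem:lower} with $\zeta_{ij}=\phi(x_j)-[\phi]_i$, and put $\xi=\beta^\delta b(S)\one\{S\ge\eps\}/(1+R)$.

Split $\nabla_eu=u_j-u_i$. By \eqref{eq:pasym} and the ergodic theorem, the coefficient of $u_i$ converges in mean to a multiple of the integral of $w_i\overline{(\phi-[\phi]_i)}$ over the annulus, which is zero. The terms with $u_j$ give
\[
\frac1m\,\E\Big[\xi_LU_L\sum_iw_i(0)\,\overline{(\Phi-[\phi]_i)}\Big]+o(1),
\]
where the sum runs over the hubs with $\eps\le|x_i|\le1/\eps$. This sum is an integrable function of $\Pi$, and $\xi$ is bounded. So Lemma~\ref{lem:equi} applies after truncation, and the limit is $(\E\xi/\kappa)\,\En^\eps(F,\Phi)$. By Lemma~\ref{lem:indep}, the term with $|\zeta_e|^2$ tends to $(\E\xi/\kappa)\,\En^\eps(\Phi)$. Therefore
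\[
\liminf\En_L(U_L)\ge\frac{\E\xi}\kappa\big(2\Re\En^\eps(F,\Phi)-\En^\eps(\Phi)\big).
\]
Let $\Phi\to F$ boundedly in probability, and then let $\eps\downarrow0$.\qed

\paragraph{Flattening on all small scales.}
We use the construction of Section~\ref{sec:flat} with $r(t)=\eta t^{-1/d}$, and write $\ell=\tau^{-1/d}$. Since $a>1$ and $\alpha<2$, we can choose $\vartheta$ with $(q-d-2)^+<\vartheta<d(a-1)$. Splitting the integral at $|x|=\ell$ gives, for $r\le\ell$,
\[
Q_r(f)\le CQ_\ell(f)+C\ell^{d+2-q}(\ell/r)^\vartheta\,\E|\nabla f(0)|^2.
\]
By Lemma~\ref{lem:flat}(i), $\E|\nabla f_t(0)|^2$ grows at most by the factor $(t/\tau)^{C\eta^d}$. Fix $\eta$ so small that $\vartheta/d+C\eta^d<a-1$. Parts (iii) and (iv) of the lemma then give, for all $t>\tau$,
\begin{equation}\label{eq:new}
\M\sum_{\tau<t_j\le t}e_j(f_t)\le C\ell^{-\alpha}\Big(\ell^{q-d}Q_\ell(f_\tau)+\ell^2\,\E|\nabla f_\tau(0)|^2\Big)+C\,\M\sum_{t_i\le\tau}(t_i/\tau)^ae_i(f_\tau).
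\end{equation}

\paragraph{Proof of (D).}
Let $\Phi$ be smooth and $\tau$ large. As $\alpha>0$, we can choose $c$ with $(a-1)/(q-d)<c<1/d$. Start from $z_i=0$ and $f_\tau=\chi\phi$, where
\[
\chi(x)=1\wedge\frac1{\eps'}\operatorname{dist}\Big(x,\bigcup_{t_i\le\tau}B(x_i,\eps't_i^{-c})\Big).
\]
Then $e_i(f_\tau)\le C_{\eps'}t_i^{-a+c(q-d)}$, which is integrable over $t_i\le\tau$. By \eqref{eq:new} and Lemma~\ref{lem:flat}(ii), $\M\sum_{t_i\le t}e_i(f_t)$ is bounded in $t$. Each $\En^\eps$ is convex and lower semicontinuous. So any weak limit point $F$ of $f_t(0)$ in $H$, as $t\to\infty$, has $\En(F)<\infty$. By Lemma~\ref{lem:flat}(iii),
\[
\E|F-\Phi|^2\le C\ell^{q-d}Q_\ell(\phi)+C\,\P(\chi(0)\ne1).
\]
This tends to zero if we let $\eps'\downarrow0$ and then $\tau\to\infty$.\qed

\paragraph{Regularising a wave of finite energy.}
For (U) we have to approximate every bounded element of the domain of $\En$. The difficulty is that such a wave can be rough wherever $\Pi$ happens to have a hole. We remove this effect by averaging over the late points.

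Let $F$ be bounded with $\En(F)<\infty$. Let $z_i^*$ minimise $\int w_i|f-z|^2$, and let $e_i^*$ be the minimum. By dominated convergence,
\[
\Delta_\tau:=\M\sum_i\big(1\wedge(t_i/\tau)^a\big)e_i^*\to0\qquad\text{as }\tau\to\infty.
\]
Put $f^\circ=\E[f\mid\F_\tau]$, and $z_i=\E[z_i^*\mid\F_\tau]$ for $t_i\le\tau$. Define
\[
f_\tau=\Av_hf^\circ,\qquad\text{where }h(x)=\min\Big\{\ell,\ \tfrac14\min_{t_i\le\tau}|x-x_i|\Big\}.
\]
By \eqref{eq:avg} and Jensen's inequality, every $\F_\tau$-measurable $i$-weight $W$ with $t_i\le\tau$ satisfies
\begin{equation}\label{eq:old}
\int W|f_\tau-z_i|^2\le C\int W|f^\circ-z_i|^2\le C\,\E\Big[\int W|f-z_i^*|^2\,\Big|\,\F_\tau\Big].
\end{equation}

\begin{lemma}\label{lem:reg}
We have $\ell^{q-d}Q_\ell(f_\tau)+\ell^2\,\E|\nabla f_\tau(0)|^2+\E|f_\tau(0)-f^\circ(0)|^2\le C\ell^\alpha\Delta_\tau$.
\end{lemma}
\begin{proof}
The maps $(x,t)\mapsto(\lambda x,\lambda^{-d}t)$ preserve the law of $\Pi$, so we may assume $\tau=\ell=1$. For $x,x'\in\R^d$ put $D=1+|x-x'|$ and
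\[
N(x,x')=\sum_{1<t_j\le2}\big(D+|x_j-x|+|x_j-x'|\big)^{-q-d}.
\]
The $j$-th term has integral at most $Cw_j(x)$ over $x'$, and at most $Cw_j(x')$ over $x$. In that term we use $|f(x)-f(x')|^2\le2|f(x)-z_j^*|^2+2|f(x')-z_j^*|^2$. This gives
\[
\E\int N(0,x)\,|f(x)-f(0)|^2\dd x\le C\Delta_1.
\]
Let $D'\ge D$ be minimal such that the closed ball of radius $D'$ around $x$ contains at least $D^d$ of the points in the sum. Then $N\ge D^d(4D')^{-q-d}$, and $D'/D$ has uniformly bounded moments. So $\E[1/N]\le CD^q$. Since $N$ is independent of $\F_1$, the Cauchy--Schwarz inequality yields
\[
|f^\circ(x)-f^\circ(0)|^2\le C(1+|x|)^q\,\E\big[N(0,x)|f(x)-f(0)|^2\,\big|\,\F_1\big].
\]
Hence $Q_1(f^\circ)\le C\Delta_1$.

For any constant $z$ and almost every $x$,
\[
h(x)^2|\nabla f_1(x)|^2+|f_1(x)-z|^2\le C\int_{|v|\le2}|f^\circ(x+h(x)v)-z|^2\dd v.
\]
Where $h(x)=1$, take $z=f^\circ(x)$. This region contributes at most $CQ_1(f^\circ)$ to the mean of $|\nabla f_1|^2+|f_1-f^\circ|^2$. Where $h(x)=\frac14|x-x_i|<1$, take $z=z_i$ and use $1\le h^{-2}\le C|x-x_i|^{-q}$, which holds as $q>2$. By \eqref{eq:avg} and \eqref{eq:old}, this region contributes at most $C\,\M\sum_{t_i\le1}t_i^ae_i^*\le C\Delta_1$.

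Isolated points are removable for $d\ge2$, so $f_1\in H^1_{\rm loc}$. Finally, $Q_1(f_1)\le2Q_1(f^\circ)+C\,\E|f_1(0)-f^\circ(0)|^2$.
\end{proof}

\paragraph{Proof of (U).}
Fix $\eps$ and $n$, and let $\tau>1/\eps$. Run the flattening from these initial data up to time $L^d$, and put $u_j=z_j$ for all vertices of $\G_L$. This is a wave that depends only on $\Pi$ and is bounded by $\sup|F|$. By \eqref{eq:new}, \eqref{eq:old} and Lemma~\ref{lem:reg},
\begin{equation}\label{eq:small}
\M\sum_{\tau<t_j\le t}e_j(f_t)\le C\Delta_\tau\qquad\text{for all }t>\tau.
\end{equation}

The root arrives at time $t=SL^d$, and $U=\Av_{h_t}f_{t-}(0)$ if $t>\tau$. By \eqref{eq:avg} with $W\equiv1$, $\Av_{h_t}$ is bounded in mean square and moves $f_\tau$ by at most $Cr(t)^2\,\E|\nabla f_\tau(0)|^2$ in mean square. Lemma~\ref{lem:flat}(iii) and Lemma~\ref{lem:reg} therefore give
\begin{equation}\label{eq:close}
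\limsup_{L\to\infty}\E|U-F|^2\le C\ell^\alpha\Delta_\tau+C\,\E|f^\circ(0)-F|^2,
\end{equation}
which tends to zero as $\tau\to\infty$.

\emph{Non-principal edges.} All three kernels satisfy $g(s,t)\ge c(s\wedge t)^\gamma(s\vee t)^{1-\gamma}$. So there are on average at most $C\tau$ edges per unit volume between points that arrive before time $\tau$. They contribute $O(L^{\alpha-d})=o(1)$.

For the other edges, put $\omega_i(x)=1\wedge(\eps/|x-x_i|+\eps|x-x_i|)$ if $i$ is a hub, and $\omega_i\equiv1$ otherwise. Then $\omega_iw_i$ is an $i$-weight. A non-principal pair with $t_i<t_j$ has $\omega_i(x_j)=1$ or $s_j<\eps$. Apply \eqref{eq:pbound} and \eqref{eq:sample}. Then use \eqref{eq:small} for $t_i>\tau$, and Lemma~\ref{lem:flat}(ii) with \eqref{eq:old} for $t_i\le\tau$. We obtain
\[
\limsup_{L\to\infty}\En_L^{\rm np}(U)\le C\Delta_\tau+C\,\M\sum_i\int\omega_iw_i|f-z_i^*|^2+C\,\En(F)\int_0^\eps b.
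\]
The last two terms do not depend on $\tau$ and vanish as $\eps\downarrow0$.

\emph{Principal edges.} Attribute each principal pair to its light endpoint. By \eqref{eq:pasym},
\[
\mathcal S\Big[\frac{|\nabla_eu|^2}{1+R_e^n}\Big]=\frac1m\,\E\Big[\xi_L\sum_iw_i(0)|U-z_i|^2\Big]+o(1),\qquad\text{where }\xi=\frac{\beta^\delta b(S)\one\{S\ge\eps\}}{1+R^n}.
\]
The sum runs over the hubs with $\eps\le|x_i|\le1/\eps$, so it has a Poisson number of bounded terms. Let $L\to\infty$ and then $\tau\to\infty$. By \eqref{eq:close} and martingale convergence, we may replace $U$ by $F$ and $z_i$ by $z_i^*$. By Lemma~\ref{lem:indep}, the limit is at most $(\E\xi/\kappa)\,\En(F)$.

As $\eps\downarrow0$ and $n\to\infty$ we have $\E\xi\to\kappa$. Lemma~\ref{lem:upper} and a diagonal argument now give (U). By Proposition~\ref{prop:crit}, the proof of Theorem~\ref{thm:main} is complete.\qed

\appendix
\section{Elements of Dirichlet form theory}

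We prove Proposition~\ref{prop:crit}. Let $A_L=T_L(I-P_{L,k})$, and let $A=A_k$ be the self-adjoint operator associated with $\En$.

\paragraph{Resolvents.}
Let $V_L\to\Phi$. The element $U_L=(1+A_L)^{-1}V_L$ minimises $\En_L(U)+\|U-V_L\|_L^2$, and $F=(1+A)^{-1}\Phi$ minimises $\En(F)+\|F-\Phi\|^2$. Projection onto a centred disc in $\mathbb C$ does not increase any of the energies. So the resolvents and semigroups preserve bounds on the modulus.

By uniform integrability of $\nu_L$ and Lemma~\ref{lem:indep}, every sequence has a subsequence along which $U_L\rightharpoonup F'$ for some bounded $F'$. Along it,
\[
\|U_L-V_L\|_L^2=\|U_L-F'\|_L^2+\|F'-\Phi\|^2+o(1).
\]
By (L), (U) and minimality of $U_L$,
\[
\En(F')+\|F'-\Phi\|^2+\limsup\|U_L-F'\|_L^2\le\En(F)+\|F-\Phi\|^2.
\]
Hence $F'=F$ and $U_L\to F$.

\paragraph{Semigroups.}
On $[0,\infty)$ the function $e^{-t\lambda}$ is a uniform limit of polynomials in $(1+\lambda)^{-1}$. Thus $e^{-tA_L}V_L\to e^{-tA}\Phi$. If $n_L/T_L\to t$, then
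\[
\sup_{0\le\lambda\le2T_L}\frac{|(1-\lambda/T_L)^{n_L}-e^{-t\lambda}|}{1+\lambda}\to0.
\]
So $P_{L,k}^{n_L}V_L\to e^{-tA}\Phi$ whenever $\Phi$ is the image of a bounded element under the resolvent. By (D) such $\Phi$ are dense, and the convergence extends to all bounded $\Phi$.

By the Markov property, the characteristic function at $(k_1,\dots,k_n)$ of the rescaled increments of $Y$, given the graph, is
\[
P_{L,k_1}^{\lfloor t_1T_L\rfloor}P_{L,k_2}^{\lfloor t_2T_L\rfloor-\lfloor t_1T_L\rfloor}\cdots1.
\]
On $\{\0\in\Cl\}$, where $\nu_L\ge1/m$, its difference from
\begin{equation}\label{eq:char}
e^{-t_1A_{k_1}}e^{-(t_2-t_1)A_{k_2}}\cdots1
\end{equation}
therefore tends to zero in probability. In cases (a)--(c), \eqref{eq:char} is the characteristic function of the increments of $X$. We show below that in case (d) this holds, given $\Pi$, for almost all $(k_1,\dots,k_n)$. That suffices by Fourier inversion against Schwartz functions. By Lemma~\ref{lem:indep}, conditioning on $\0\in\Cl$ does not affect the limiting law of $\Pi$.

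\paragraph{Identification of the hub process.}
The form $\En_\Pi$ is closed, being an increasing limit of continuous forms. It is Markovian, since contractions reduce each of its terms. For $f\in L^2(\P\otimes\mathrm dx)$, the Fourier transform
\[
\hat f_k(x,\Pi)=\int e^{-\ii k\cdot v}f(x+v,\Pi+v)\dd v
\]
is a wave of frequency $k$. Up to a constant, this is a unitary map onto $L^2(\mathrm dk;H)$. Each truncated form can be written as $\iint K_\Pi(x,x')|f(x)-f(x')|^2\dd x\dd x'$ with a covariant kernel $K_\Pi\ge0$. Plancherel's theorem and monotone convergence therefore give
\[
\E\,\En_\Pi(f)=(2\pi)^{-d}\int\En(\hat F_k)\dd k,
\]
where the integrand uses the form for frequency $k$. By (D), $\En_\Pi$ is almost surely densely defined, and its generator is the direct integral of the operators $A_k$.

The semigroup $P_t^\Pi$ is given by covariant sub-Markov kernels, so it commutes with the transform. Hence, for almost every $k$, we have $e^{-tA_k}F=P_t^\Pi f(0)$ for all $F\in H$. This identifies \eqref{eq:char}.

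The map $(x,t)\mapsto(\lambda x,\lambda^{-d}t)$ preserves the law of $\Pi$ and multiplies time by $\lambda^\alpha$. So $\E P_t^\Pi1(0)$ does not depend on $t>0$. It is at least $|\E e^{-tA_k}1|$ for almost every $k$, and this tends to one as $t\downarrow0$. Thus the process is conservative.

Finally, suppose that the law of $X_t$ given $\Pi$ were deterministic. Then, for some $k\ne0$, $e^{-tA_k}1$ would be a non-zero constant in the domain of $\En$. But $\En(1)=\infty$ for $k\ne0$, because $\int_0^1t^{-a}\dd t=\infty$.\qed

\begin{thebibliography}{99}
\bibitem{BLM} J.~B\"aumler, L.~L\"uchtrath and C.~M\"onch. Recurrence of strong-decay inhomogeneous long-range percolation clusters. arXiv:2608.25201 (2026).
\bibitem{BT} N.~Berger and Y.~Tokushige. Scaling limits for random walks on long range percolation clusters. Preprint (2024).
\bibitem{BCKW} M.~Biskup, X.~Chen, T.~Kumagai and J.~Wang. Quenched invariance principle for a class of random conductance models with long-range jumps. \emph{Probab. Theory Related Fields} 180 (2021).
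\bibitem{CM} D.~Cioranescu and F.~Murat. A strange term coming from nowhere. In: \emph{Topics in the Mathematical Modelling of Composite Materials}. Birkh\"auser, 1997.
\bibitem{CS} N.~Crawford and A.~Sly. Simple random walk on long-range percolation clusters II: scaling limits. \emph{Ann. Probab.} 41 (2013).
\bibitem{DFGW} A.~De Masi, P.~A.~Ferrari, S.~Goldstein and W.~D.~Wick. An invariance principle for reversible Markov processes. Applications to random motions in random environments. \emph{J. Stat. Phys.} 55 (1989).
\bibitem{DT} B.~Dembin and V.~Tassion. Almost sharp sharpness for Poisson Boolean percolation. Preprint (2022).
\bibitem{FIN} L.~R.~G.~Fontes, M.~Isopi and C.~M.~Newman. Random walks with strongly inhomogeneous rates and singular diffusions: convergence, localization and aging in one dimension. \emph{Ann. Probab.} 30 (2002).
\bibitem{GHMM} P.~Gracar, M.~Heydenreich, C.~M\"onch and P.~M\"orters. Recurrence versus transience for weight-dependent random connection models. \emph{Electron. J. Probab.} 27 (2022).
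\bibitem{GM} G.~R.~Grimmett and J.~M.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430 (1990).
\bibitem{KV} C.~Kipnis and S.~R.~S.~Varadhan. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \emph{Comm. Math. Phys.} 104 (1986).
\bibitem{KS} K.~Kuwae and T.~Shioya. Convergence of spectral structures: a functional analytic theory and its applications to spectral geometry. \emph{Comm. Anal. Geom.} 11 (2003).
\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.
\bibitem{Mon} C.~M\"onch. Inhomogeneous long-range percolation in the weak decay regime. \emph{Probab. Theory Related Fields} 189 (2024).
\bibitem{Mos} U.~Mosco. Composite media and asymptotic Dirichlet forms. \emph{J. Funct. Anal.} 123 (1994).
\bibitem{ZP} V.~V.~Zhikov and A.~L.~Piatnitski. Homogenization of random singular structures and random measures. \emph{Izv. Math.} 70 (2006).
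\end{thebibliography}

\end{document}
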